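\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{remark}[lemma]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\slow}{\mathrm{slow}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mU}{\mathcal{U}}
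\newcommand{\mW}{\mathcal{W}}

\title{Approximate Matching and Vertex Cover in\\ $\Ot(\log^{1/3} n)$ Massively Parallel Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maximum matching and minimum vertex cover in the Massively Parallel Computation (MPC) model with $n^\delta$ space per machine. Ghaffari and Uitto (SODA'19) and Onak (2018) obtained constant approximations in $\Ot(\sqrt{\log n})$ rounds, and improving this bound is a central question of the area. Azarmehr, Behnezhad, Ghafari, and Sudan (2025) showed that a better non-adaptive Local Computation Algorithm (LCA) would give a polynomial improvement, and then proved that no such LCA exists. Is $\sqrt{\log n}$ the true complexity, or only the limit of one method?

\smallskip
We show that it is not the true complexity. For every constant $\delta>0$, we compute constant approximations of both problems in $O(\log^{1/3} n\cdot(\log\log n)^2)$ rounds, with $O(n^\delta)$ space per machine and $O(m+n^{1+\delta})$ total space. By a known reduction, the same bound holds for $(1+\epsilon)$-approximate matching.

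\smallskip
The algorithm splits the edges into pieces that compete for the vertices, and lets each piece choose a cover after looking at only $n^{o(1)}$ of its vertices. Our main tool is a container theorem for graphs with few large eigenvalues. It gives a small family of vertex sets that nearly contain every independent set, such that almost all edges inside each set fall into small clusters of low overlap. The containers and the clusters are computed by small circuits, so a single machine can find them even if the piece is far too large to store.
\end{abstract}

\section{Introduction}

The Massively Parallel Computation (MPC) model \cite{KSV10,GSZ11} counts the communication rounds that a group of machines needs to solve a problem whose input fits on none of them. For graphs on $n$ vertices, the most demanding setting is the \emph{truly sublinear} one, where a machine stores $n^\delta$ words for an arbitrarily small constant $\delta>0$.

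Maximum matching (MM) and minimum vertex cover (MVC) have long served as test problems for the model. Constant approximations take $O(1)$ rounds with superlinear space per machine \cite{LMSV11}, and $O(\log\log n)$ rounds with near-linear space \cite{GGKMR18,BHH19}. With truly sublinear space, the best published bound is $\Ot(\sqrt{\log n})$, due to Ghaffari and Uitto \cite{GU19} and Onak \cite{Onak18}.

\paragraph{Where $\sqrt{\log n}$ comes from:} Both algorithms speed up a process that halves the maximum degree $\log n$ times. To perform $t$ halvings at once, they sample a subgraph of degree $2^{O(t)}$ and send the $t$-hop neighborhood of every vertex to one machine. This neighborhood has size $2^{O(t^2)}$, so $t$ can be at most about $\sqrt{\log n}$. Can one do more than $\sqrt{\log n}$ halvings at a time?

\subsection{Why the $\sqrt{\log n}$ Barrier Matters}

The same calculation has limited the algorithms for several other problems, including maximal independent set, low-outdegree orientation, and densest subgraph. Ghaffari and Grunau \cite{GG25} and Mitrovi\'c, Pan, and Sheu \cite{MPS26} recently got past it for problems that are solved by peeling vertices below a \emph{fixed} degree threshold. In matching the threshold changes at every step, and both papers single out matching as a major open problem. From below, there is a conditional $\Omega(\log\log n)$ bound for component-stable algorithms \cite{GKU19}.

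\paragraph{The route through non-adaptive LCAs:} Azarmehr, Behnezhad, Ghafari, and Sudan \cite{ABGS25} examined a natural plan of attack, which is to collect something smaller than a full neighborhood. They showed that a non-adaptive LCA for MVC with $\Delta^{(\log\Delta)^{1-\epsilon}}$ queries, on graphs of maximum degree $\Delta$, would lead to a $(\log n)^{1/2-\Omega(\epsilon)}$-round MPC algorithm for MM. They then proved that every such LCA needs $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ queries. This left open whether a faster MPC algorithm exists at all.

\subsection{Our Main Contribution}

We give such an algorithm.

\begin{tcolorbox}[colback=black!6,boxrule=0pt,arc=2pt]
\begin{theorem}\label{thm:main}
For every constant $\delta\in(0,1)$, there is a randomized MPC algorithm that, given a graph with $n$ vertices and $m$ edges, computes with high probability an $O(1)$ approximation of maximum matching and an $O(1)$ approximation of minimum vertex cover in
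\[O\big(\log^{1/3} n\cdot(\log\log n)^2\big)\]
rounds. It uses $O(n^\delta)$ space per machine and $O(m+n^{1+\delta})$ total space.
\end{theorem}
\end{tcolorbox}

The approximation ratio does not depend on $\delta$. Mitrovi\'c and Sheu \cite{MS25} showed that, for constant $\epsilon$, a $(1+\epsilon)$-approximate matching in a general graph can be computed in MPC by $O(\epsilon^{-7}\log(1/\epsilon))$ calls to any constant approximation, with $O(1)$ further rounds per call. This gives the following.

\begin{corollary}
For every constant $\epsilon>0$, a $(1+\epsilon)$ approximation of maximum matching can be computed within the bounds of Theorem~\ref{thm:main}.
\end{corollary}

Theorem~\ref{thm:main} does not reach $\poly(\log\log n)$ rounds, and it says nothing about maximal matching or maximal independent set. It also makes real use of the fact that the model does not charge for local computation. Our machines work within their space bound, but they run an exhaustive search that takes exponential time.

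\subsection{Perspective: The Need for New Algorithmic Techniques}

The lower bound of \cite{ABGS25} builds on the construction of Kuhn, Moscibroda, and Wattenhofer \cite{KMW16}. It takes $n$ to be superpolynomial in $\Delta$, so that everything an algorithm explores is a tree. The hard case for MPC is different: there $n=\poly(\Delta)$, and a random walk cannot keep spreading for long before it runs out of vertices. We exploit this fact, which is invisible to an algorithm that only explores trees.

The closest earlier use of this fact that we know is by Davies-Peck \cite{DP26}. He uses a variant of the clustering of \cite{MPX13} to lower the ``effective degree'' of a graph, and lets clusters compete for the capacity of the vertices. This gives an $O(\log n/\log^2\log n)$-round algorithm in the LOCAL model, where a cluster center can read its whole cluster. In MPC a cluster need not fit on a machine, and we must also simulate many rounds of the competition at once.

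\paragraph{Our new technique:} We resolve both issues with a container theorem (Theorem~\ref{thm:container}). Containers originate in \cite{KW82,BMS15,ST15}, and were used to analyze sampling algorithms in \cite{BS23}. Our proof draws on the study of small-set expansion. It uses the dichotomy between small non-expanding sets and few large eigenvalues of Arora, Barak, and Steurer \cite{ABS15}, the idea of conditioning until global correlation is small \cite{BRS11,RT12}, and the link between expansion and flat eigenspaces of Barak et al.\ \cite{BBHKSZ12}. Independent sets in graphs with few large eigenvalues are also studied in \cite{BHSV25}. What we need beyond these ideas is that all clusters be computed by small circuits from information that is fixed in advance. For this we combine a regularity argument in the style of \cite{FK99,TTV09} with a tensor power argument.

\section{Technical Overview}

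This section is informal. Let $L=\log n$, $B=L^{1/3}$, and $t=L^{2/3}$, and ignore factors of $\log L$. We describe how to find a vertex cover. The matching is found at the end, in a low-degree graph formed by the edges that we sample along the way.

We keep a partition of the edges into \emph{pieces}. A vertex may appear in many pieces, and it divides one unit of cost among them in \emph{shares}. In one \emph{step}, each piece chooses a cover of its own edges that is cheap under the current shares, and each vertex doubles the weight of the pieces that used it. If every vertex is in at most $2^k$ pieces, then after $O(k)$ steps the frequently used vertices form a constant approximation of MVC. We will have $k\approx t$, and we group the steps into about $B$ \emph{phases} of $B$ steps each. The goal is to run a phase in $O(\log L)$ rounds.

A piece cannot find an exact cover that fast, so we allow it two kinds of failure in a phase. It may \emph{miss} a $2^{-t}$ fraction of its edges, measured by a weight that is then multiplied by $2^t$ on the missed edges. This is the reweighting scheme of Clarkson \cite{Cla95}, which was applied to matching in \cite{AG18,Ass24}. It may also \emph{move} edges into new pieces that are smaller by a factor of at least $2^t$. Each kind of failure can happen to an edge only $O(L/t)=O(B)$ times, so every edge is covered in most phases. The new pieces may overlap, and they inherit weight from their parent as in learning with branching experts \cite{GCGM13}. To keep $k$ small, clusters that are smaller by a factor of $2^d$ may only have overlap about $2^{d/B}$.

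\paragraph{Step 1: Describing a large piece on one machine.} We run truncated random walks and move the edges on which they fail to spread into new pieces. What remains has few eigenvalues above $2^{-O(t)}$. Power iteration then gives every vertex a short \emph{feature vector}, such that each independent set is nearly contained in an almost independent set that a small circuit can recognize from the features. A random sample of vertices and edges, with their features, is a \emph{model} of the piece. It fits on one machine, and it suffices for evaluating all small circuits.

\paragraph{Step 2 (main challenge): Choosing a cover from very few shares.} To simulate $B$ steps at once, the choice of a piece may depend on only $2^{O(t)}$ other pieces, since then its $B$-step dependencies have size $2^{O(Bt)}=\poly(n)$. So the piece must choose after seeing only $2^{O(t)}$ shares. This is possible if it has only $2^{2^{O(t)}}$ options.

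Given any family of almost independent sets, we pass to a large subfamily in which two random vertices are nearly uncorrelated. The container consists of the vertices that belong to a noticeable fraction of its sets. The endpoints of an edge in the container are negatively correlated, since they rarely appear together. Such a gap between local and global correlation forces small non-expanding sets, which we take as clusters.

The difficulty is that clustering removes edges and exposes new ones, layer after layer. The usual way to find each layer's clusters is a random walk on the remaining edges, which the model cannot perform. We prove instead that every layer has a cluster that is computed by a small circuit from the \emph{original} features. If there were none, a high tensor power of the correlation would give the layer more large eigenvalues than Step~1 allows. So the machine can find all layers by exhaustive search.

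\paragraph{Putting things together.} With $R$ phases, we need $Rt\gtrsim L$ for the failures and $RB\gtrsim k$ for the shares. Step~1 forces $k\gtrsim t$, and space forces $Bk\lesssim L$. These constraints give $R\approx L^{1/3}$.

\paragraph{Paper Organization.} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} presents the algorithm and states the lemma on models that it relies on. Section~\ref{sec:analysis} derives Theorem~\ref{thm:main} from this lemma. Sections~\ref{sec:features} and~\ref{sec:container} construct the features and prove the container theorem, and Section~\ref{sec:model} combines them to prove the lemma.

\section{Preliminaries}\label{sec:prelim}

We write $\mu(G)$ for the size of a maximum matching. Every matching $M$ and vertex cover $K$ satisfy $|M|\le\mu(G)\le|K|$. So if $|K|=O(|M|)$, both are constant approximations.

In each MPC round, the machines compute on their own data and then exchange messages. No machine may store, send, or receive more than $O(n^\delta)$ words. Sorting, prefix sums, and searching take $O(1)$ rounds \cite{GSZ11}. We use them without comment to aggregate, broadcast, look up records, and sample from weighted lists. ``With high probability'' (w.h.p.) means with probability $1-n^{-C}$ for any desired constant $C$. We assume that $n$ is large in terms of $\delta$.

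\paragraph{Parameters.} Logarithms are in base two, and $L=\lceil\log n\rceil$. Let $\eta\le 1/500$ be a small enough constant multiple of $\delta$, and set
\begin{gather*}
r=2^{\lceil\eta L\rceil},\qquad B=\lceil L^{1/3}\rceil,\qquad t=B^2,\qquad \tau=2^{-2t},\qquad\theta=2^{-100t},\\
\kappa=\frac{20\log L}{B},\qquad k=\lceil42\kappa L\rceil,\qquad R=\lceil16k/B\rceil.
\end{gather*}
Then $L\le Bt$, $k=\Theta(t\log L)$, $R=O(B\log L)$, and $2^{O(k)}=r^{o(1)}$. The exponent in $r^{O(1)}$ is always an absolute constant, so the choice of $\eta$ makes it at most $n^{\delta/2}$. Other hidden constants may depend on $\delta$.

The next claim is graph exponentiation \cite{LW10}. Its proof is in Appendix~\ref{apx}.

\begin{claim}\label{clm:simulate}
Consider a $T$-round algorithm on a directed graph of outdegree $2^{O(k)}$. Suppose that states have $r^{O(1)}$ bits, and that the next state of a node is determined by its own state and those of its out-neighbors. Then the algorithm can be run in $O(\log L+Tk/L)$ MPC rounds, with $r^{O(1)}$ space per node. For $T=O(B)$ this is $O(\log L)$ rounds.
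\end{claim}

\begin{definition}[Weighted graphs]
Let $\pi$ be a probability measure on $V$ with full support. We use $\ip fg=\E_\pi[fg]$ and $\|f\|=\ip ff^{1/2}$ for functions on $V$. A symmetric nonnegative measure $\omega$ on $V\times V$ has the self-adjoint \textbf{operator} $Pf(v)=\sum_u\omega(v,u)f(u)/\pi(v)$, so that $\ip{\one_S}{P\one_T}=\omega(S\times T)$. We call $(V,\pi,\omega)$ a \textbf{weighted graph} if $\omega(\{v\}\times V)\le\pi(v)$ for all $v$. A \textbf{subgraph} is a symmetric measure $\omega'$ with $0\le\omega'\le\omega$.
\end{definition}

The operator of a weighted graph has norm at most $1$ on $L^1(\pi)$, $L^2(\pi)$, and $L^\infty(\pi)$. For vectors in $\mathbb R^N$ we write $x\cdot y$ and $|x|$ for the usual inner product and length.

\begin{definition}[Clusters]
For an integer $t\le d\le L$, a \textbf{cluster of depth $d$} is a set $S$ with $\pi(S)\le4\cdot2^{-d}$. Its \textbf{price} is $c(d)=\lceil20\kappa d\rceil\le21\kappa d$. The \textbf{load} of a family of clusters at $v$ is the sum of $2^{-c(d)}$ over the clusters that contain $v$. A pair is \textbf{inside} a cluster if the cluster contains both of its vertices.
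\end{definition}

Circuits are Boolean and have fan-in two. A linear threshold function of $N$ bits, with arbitrary real weights, can be written with integer weights of $O(N\log N)$ bits \cite{Mur71}. It therefore has a circuit of size $N^{O(1)}$.

\section{The Algorithm}\label{sec:alg}

The core algorithm takes a graph $G_0$ with $n_0\le n$ vertices and at most $n^{1+\eta}$ edges, and has a small additive error. Both restrictions are removed in Section~\ref{sec:analysis}.

\subsection{Pieces and Shares}

The algorithm maintains a collection of \emph{pieces}. A piece $A$ has a vertex set $V_A$. Every edge $e$ belongs to exactly one piece, which contains both of its endpoints, and has a weight $q_e$. For $v\in V_A$, the pair $(v,A)$ is a \emph{copy} of $v$ and has a weight $z(v,A)$. The total weight of $v$ and the \emph{share} of the copy are
\[Z(v)=\sum_{A:\,v\in V_A}z(v,A),\qquad w(v,A)=z(v,A)/Z(v).\]
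Initially there is one piece, it contains everything, and all weights are $1$. Weights will always be powers of two with exponents $O(L\log L)$ in absolute value.

At the start of a phase, let $w_0(v,A)$ be the share rounded up to a power of $4$, and define
\[\mass(A)=\sum_{v\in V_A}w_0(v,A),\qquad\pi_A(v)=w_0(v,A)/\mass(A).\]
Note that $\sum_A\mass(A)\le4n_0$. Let $\ell=n_02^{4k}$ and $D=2^{4k+2B+1}$.

\begin{definition}[Sampled graphs]\label{def:sample}
Draw $\ell$ edges independently, with probabilities proportional to $q$. A copy $(v,A)$ is \textbf{heavy} if more than $Dw_0(v,A)$ samples belong to $A$ and are incident to $v$. The multigraph $H_A$ on $V_A$ consists of the samples in $A$ with no heavy endpoint. Let $\omega_A(u,v)$ be the multiplicity of $uv$ in $H_A$ divided by $D\cdot\mass(A)$.
\end{definition}

Thus $(V_A,\pi_A,\omega_A)$ is a weighted graph, and $H_A$ has maximum degree at most $D$.

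\subsection{Models and Certificates}

The following lemma is all that the algorithm needs to know about a piece. We prove it in Sections~\ref{sec:features}--\ref{sec:model}.

\begin{lemma}\label{lem:model}
Suppose that every vertex has at most $2^{k+R}$ copies, and that $\pi_A(v)\ge2^{-2L}$ for every copy. In $O(\log L)$ rounds and $nr^{O(1)}$ total space, we can compute for every piece $A$ a family $\mC_0(A)$ of clusters, a \textbf{feature vector} $\Phi(v,A)$ for each $v\in V_A$, and a \textbf{model}. Feature vectors and models have $r^{O(1)}$ bits. The model determines a list $\mN_A$ of \textbf{certificates}, which can be enumerated in space $r^{O(1)}$. W.h.p.\ the following hold.
\begin{enumerate}[label=(\roman*)]
\item $|\mN_A|\le2^{2^{13t}}$, and $\mC_0(A)$ has load at most $1/2$ at every vertex.
\item A certificate has $r^{O(1)}$ bits. It describes a \textbf{container} $C\subseteq V_A$, and a family of clusters with load at most $1/(2B)$ at every vertex. The certificate and $\Phi(v,A)$ determine which of these sets contain $v$.
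\item For every certificate, the pairs of $C\times C$ that are inside no cluster of $\mC_0(A)$ and no cluster of the certificate have $\omega_A$-measure at most $3\tau$.
\item For every independent set $I$ of $H_A$, some certificate has $\pi_A(I\setminus C)\le4\cdot2^{-3B}$.
\end{enumerate}
\end{lemma}

\subsection{The Full Algorithm}

\begin{tcolorbox}[colback=white,boxrule=0.6pt,arc=0pt]
\textbf{Algorithm 1.} Run $R$ phases, each as follows.
\begin{enumerate}
\item Sample the graphs $H_A$ (Definition~\ref{def:sample}) and apply Lemma~\ref{lem:model}.
\item For $i=1,\dots,B$, perform a \emph{step}:
\begin{enumerate}
\item Every piece $A$ draws $2^{14t}$ independent vertices from $\pi_A$. It picks the certificate in $\mN_A$ that maximizes the sum of $w(v,A)/w_0(v,A)$ over the drawn vertices in its container $C$. Let $K_i(A)$ consist of $V_A\setminus C$ and the heavy vertices of $A$.
\item Double $z(v,A)$ for all pieces $A$ and all $v\in K_i(A)$.
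\end{enumerate}
\item Every nonempty cluster $S$ of $\mC_0(A)$ or of a picked certificate becomes a new piece, a \emph{child} of $A$, with vertex set $S$. If its depth is $d$, its copies get the weights $2^{-c(d)}z(v,A)$. The piece $A$ keeps all of its own copies.
\item An edge of $A$ that is inside one of these clusters is \emph{moved} to the first such child. Any other edge of $A$ is \emph{covered} if it has an endpoint in each of $K_1(A),\dots,K_B(A)$, and is \emph{missed} otherwise. Multiply $q_e$ by $2^t$ for every missed edge $e$.
\end{enumerate}
Let $U$ be the union of all graphs $H_A$ from all phases. Output $K=\{v:Z(v)\ge2^{BR/8+R}\}$, and a constant-approximate matching $M$ of $U$.
\end{tcolorbox}

\section{Matching and Vertex Cover Upper Bound}\label{sec:analysis}

In this section we assume Lemma~\ref{lem:model}. The guarantee of Algorithm~1 is as follows.

\begin{lemma}\label{lem:additive}
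There is an absolute constant $c_0$ such that, w.h.p., Algorithm~1 outputs a matching $M$ and a vertex cover $K$ of $G_0$ with $|K|\le c_0|M|+n_0/L$. It takes $O(B\log^2L)$ rounds and $nr^{O(1)}$ total space.
\end{lemma}

The additive error is removed by hashing the vertices, a variant of vertex sparsification \cite{AKL16}. The proof is in Appendix~\ref{apx}.

\begin{claim}\label{clm:hash}
Within the same bounds, on any graph with at most $n$ vertices and $n^{1+\eta}$ edges, we can compute w.h.p.\ a matching $M$ and a vertex cover $K$ with $|K|\le400c_0|M|$.
\end{claim}

These two statements give the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the filtering argument of \cite{LMSV11}, in the form used in \cite[Section 8]{ABGS25}. While $m'>n^{1+\eta}$ edges remain, sample each of them with probability $p=n^{1+\eta}/(2m')$. Apply Claim~\ref{clm:hash} to the sample, and delete the vertices of $K$ and of $M$. Except with probability $2^ne^{-n}$, every vertex set that spans more than $n/p$ edges spans a sampled edge. So at most $n/p=2m'/n^\eta$ edges survive. After $O(1/\eta)$ iterations, one more call handles all remaining edges.

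The matchings are vertex-disjoint, and the deleted vertices form a vertex cover that is at most $400c_0+2$ times as large as their union.
\end{proof}

The rest of this section proves Lemma~\ref{lem:additive}. We condition on the conclusions of Lemma~\ref{lem:model}. The first claim shows, by induction over the phases, that its assumptions hold. The \emph{ancestry} of a piece is the sequence of clusters that leads to it from the initial piece.

\begin{claim}\label{clm:ancestry}
The depths in the ancestry of a piece sum to at most $2L$, and the prices sum to at most $k$. Every vertex has at most $2^{k+R}$ copies, and $\pi_A(v)\ge2^{-2L}$ for every copy.
\end{claim}
\begin{proof}
The clusters that a piece creates in a phase have total load at most $1/2+B\cdot\frac1{2B}=1$ at each vertex. So creating children at most doubles $Z(v)$, and a phase multiplies $Z(v)$ by a factor in $[1,2^{B+1}]$.

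Let $A'$ be the child of $A$ for a cluster $S$ of depth $d$. Allowing for the rounding, the value of $w_0(v,A')$ in the next phase is $2^{-c(d)}w_0(v,A)$ times a factor in $[2^{-B-3},2^{B+2}]$. Hence
\[\pi_{A'}(v)\ge2^{-2B-5}\,\pi_A(v)/\pi_A(S)\ge2^{d-2B-7}\,\pi_A(v).\]
The same bound holds with $d=0$ for $A$ itself in the next phase. Initially $\pi_A(v)=1/n_0$, and $R(2B+7)\le L$. This gives the lower bound on $\pi_A(v)$. Since $\pi_A(v)\le1$, it also shows that the depths sum to at most $2L$. The prices then sum to at most $42\kappa L\le k$.

Finally, give each copy the value $2^{-p}$, where $p$ is the total price of its ancestry. The sum of these values at a vertex at most doubles in a phase, and each value is at least $2^{-k}$.
\end{proof}

\begin{claim}\label{clm:missed}
W.h.p., in every phase, the missed edges have at most a $2^{-t}$ fraction of the total weight $q$.
\end{claim}
\begin{proof}
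A missed sample lies in $H_A$, is inside no cluster, and has both endpoints in one of the $B$ picked containers. By Lemma~\ref{lem:model}(iii), the number of missed samples is at most
\[\sum_A3B\tau D\cdot\mass(A)\le12B\tau Dn_0\le2^{-t-1}\ell.\]

To pass from the sample to all edges, fix the state at the start of the phase. Define the \emph{outcome} of the phase to record, for each copy, which sets $K_i(A)$ and which new clusters contain it. The outcome determines the set of missed edges. Prices are at most $k$ and loads are at most $1$, so a copy lies in at most $2^k$ clusters. Hence there are at most $2^{n_02^{3k}}$ outcomes.

Fix an outcome that misses more than a $2^{-t}$ fraction of the weight. By the Chernoff bound, it misses at most $2^{-t-1}\ell$ samples with probability at most $\exp(-2^{-t}\ell/8)$. Since $\ell=n_02^{4k}$, a union bound excludes all such outcomes.
\end{proof}

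\begin{claim}\label{clm:cover}
The set $K$ is a vertex cover of $G_0$.
\end{claim}
\begin{proof}
Fix an edge $e$. By Claim~\ref{clm:missed}, the total edge weight at most doubles in a phase, so it never exceeds $2^{2L+R}$. Thus $e$ is missed at most $(2L+R)/t\le R/4$ times. By Claim~\ref{clm:ancestry}, it is moved at most $2L/t\le R/4$ times. So it is covered in at least $R/2$ phases.

Follow the two copies of the endpoints of $e$ in the piece of $e$. In every step of these phases, one of their weights is doubled. So one of them is doubled at least $BR/4$ times, and it loses a factor of at most $2^k$ to prices. Its final weight is at least $2^{BR/4-k}\ge2^{BR/8+R}$.
\end{proof}

\begin{claim}\label{clm:size}
W.h.p., $|K|\le32\mu(U)+O(2^{-B}n_0)$.
\end{claim}
\begin{proof}
Define the \emph{cost} of $v$ in step $i$ as the sum of $w(v,A)$ over the pieces with $v\in K_i(A)$. Let $X$ be a minimum vertex cover of $U$. We first show that the total cost of a step is at most $|X|+13\cdot2^{-B}n_0$.

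Fix a step and a piece $A$. The function $f(v)=w(v,A)/w_0(v,A)$ takes values in $[0,2^B]$, and is fixed before the vertices of this step are drawn. By Hoeffding's inequality and Lemma~\ref{lem:model}(i), w.h.p.\ the drawn vertices estimate $\ip f{\one_C}$ within $2^{-B}$ for all containers in $\mN_A$. The set $I=V_A\setminus X$ is independent in $H_A$. So by Lemma~\ref{lem:model}(iv), the picked container satisfies
\[\ip f{\one_C}\ge\ip f{\one_I}-2^B\cdot4\cdot2^{-3B}-2\cdot2^{-B}\ge\ip f{\one_I}-3\cdot2^{-B}.\]
Equivalently, $\sum_{v\in V_A\setminus C}w(v,A)\le\sum_{v\in V_A\cap X}w(v,A)+3\cdot2^{-B}\mass(A)$. The shares of a vertex sum to $1$, so summing over the pieces gives $|X|+12\cdot2^{-B}n_0$. The heavy copies have $\sum w_0\le2\ell/D=2^{-2B}n_0$, so they add at most $2^{-B}n_0$.

A step multiplies $Z(v)$ by one plus the cost of $v$, and creating children at most doubles it. So $\log Z(v)$ is at most $R$ plus twice the total cost of $v$. Every vertex of $K$ thus has total cost at least $BR/16$. There are $BR$ steps, which gives $|K|\le16(|X|+13\cdot2^{-B}n_0)$. Finally, $|X|\le2\mu(U)$.
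\end{proof}

The graph $U$ has maximum degree at most $4DR=2^{O(k)}$, so a standard algorithm applies to it (see Appendix~\ref{apx}).

\begin{claim}\label{clm:lowdeg}
A matching of $U$ of size at least $\mu(U)/64$ can be found w.h.p.\ in $O(B\log^2L)$ rounds.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:additive}]
Claims~\ref{clm:cover}--\ref{clm:lowdeg} give the guarantee with $c_0=2048$. It remains to run a phase in $O(\log L)$ rounds.

Draw the vertices for all $B$ steps in advance. Form a directed graph on the pieces, with an arc from $A$ to $A'$ if some vertex drawn by $A$ has a copy in $A'$. Its outdegree is at most $B2^{14t}2^{k+R}=2^{O(k)}$. Each piece stores its model and the certificates that it has picked so far. For every vertex that it drew, it also stores the feature vector, the weight at the start of the phase, and the heaviness of each copy of that vertex. This takes $r^{O(1)}$ bits.

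From these data and the certificates of its out-neighbors, a piece can compute the current shares of its drawn vertices, and hence its next certificate. So Claim~\ref{clm:simulate} performs all $B$ steps in $O(\log L)$ rounds.

Each piece then broadcasts its certificates to its copies. The copies evaluate them, and each edge looks up the $2^{O(k)}$ words held by its two endpoints. This takes $O(1)$ rounds. There are at most $n2^{k+R}$ copies and $n^{1+\eta}$ edges, so the total space is $nr^{O(1)}$.
\end{proof}

\section{Constructing the Features}\label{sec:features}

We now turn to Lemma~\ref{lem:model}. Fix a piece, and write $(V,\pi,\omega)$ for its weighted graph. We first remove clusters until few large eigenvalues remain (Section~\ref{sec:decomp}), and then compute the features (Section~\ref{sec:phi}).

\subsection{Removing the Large Eigenvalues}\label{sec:decomp}

\begin{lemma}\label{lem:decomp}
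There is an $O(B)$-round algorithm on $H_A$, with states of $r^{O(1)}$ bits, that w.h.p.\ finds a family $\mC_0$ of clusters with load at most $1/2$ at every vertex and the following property. Let $\omega'$ be $\omega$ with all pairs inside these clusters removed. Then the operator of \textbf{every subgraph} of $\omega'$ has fewer than $r^3$ eigenvalues of absolute value larger than $\theta$.
\end{lemma}

The idea is to follow the level sets of a walk from a vertex $x$. In each step, the density of the walk either drops sharply or it does not. In the second case we take the level set as a cluster, for a sample of the starting points, and this makes the second case rare.

Let $a=\lceil1200t/\eta\rceil$. A \emph{type} is a sequence $\sigma=(j_0;j_1,\dots,j_i)$ of integers with $0\le j_0\le2L$ and $0\le j_1,\dots,j_i\le\log D$. Its length is $|\sigma|=i$. Let $\slow(\sigma)$ be the number of entries among $j_1,\dots,j_i$ that are less than $a$, and define
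\[h_\sigma=2^{j_0+1-j_1-\dots-j_i},\qquad b_\sigma=2^{i+1-a\cdot\slow(\sigma)}/h_\sigma.\]
A type is \emph{flat} if $h_\sigma\le r$, \emph{light} if $a\cdot\slow(\sigma)\ge\log r$, and \emph{open} if it is neither. We only consider types whose proper prefixes are all open. An open type has fewer than $2L/a$ entries that are at least $a$, and fewer than $L/a$ others. So all types have length at most $s=\lceil3L/a\rceil+1=O(B)$, and there are $2^{o(t)}$ of them.

Let $S_{(j_0)}(x)=\{x\}$ if $2^{-j_0-1}<\pi(x)\le2^{-j_0}$, and let it be empty otherwise. Let $P_0$ be the operator of $\omega$. Iteration $i=1,\dots,s$ does the following.
\begin{enumerate}
\item For each open $\sigma$ of length $i-1$, let $T_\sigma(x)=S_\sigma(x)\cup\{v:P_{i-1}\one_{S_\sigma(x)}(v)>2^{-a}\}$. Make each $x$ a \emph{$\sigma$-center} independently with probability $\min\{1,L^22^a\pi(x)/b_\sigma\}$. Add $T_\sigma(x)$ to $\mC_0$ for all $\sigma$-centers $x$.
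\item Remove all pairs inside these sets, and let $P_i$ be the operator of the remaining graph.
\item For the same types $\sigma$, let $S_{\sigma j}(x)=\{v:2^{-j-1}<P_i\one_{S_\sigma(x)}(v)\le2^{-j}\}$.
\end{enumerate}
The nonzero values of $P_i\one_S$ lie in $[1/D,1]$, so the sets $S_{\sigma j}(x)$ account for all of them.

\begin{claim}\label{clm:types}
W.h.p., for all types $\sigma$ and all $x,v\in V$,
\[h_\sigma\,\pi(S_\sigma(x))\le2^{|\sigma|+1}\qquad\text{and}\qquad\pi\{y:v\in S_\sigma(y)\}\le b_\sigma.\]
\end{claim}
\begin{proof}
Both bounds hold for length $0$. Let $\sigma$ be open of length $i-1$. Markov's inequality gives $\pi(S_{\sigma j}(x))\le2^{j+1}\pi(S_\sigma(x))$, which proves the first bound for $\sigma j$.

For the second, write $P_i(v,u)$ for the matrix entries of $P_i$, whose rows sum to at most $1$. Then
\begin{equation}\label{eq:column}
\pi\{y:v\in S_{\sigma j}(y)\}\le2^{j+1}\sum_uP_i(v,u)\,\pi\{y:u\in S_\sigma(y),\ v\in S_{\sigma j}(y)\}.
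\end{equation}
This is at most $2^{j+1}b_\sigma$, which equals $b_{\sigma j}$ if $j\ge a$. If $j<a$, then $S_{\sigma j}(y)\subseteq T_\sigma(y)$. A pair with $\pi\{y:u,v\in T_\sigma(y)\}\ge2^{-a}b_\sigma$ survives iteration $i$ with probability at most $e^{-L^2}$. So w.h.p.\ every pair with $P_i(v,u)>0$ has $\pi\{y:u,v\in T_\sigma(y)\}<2^{-a}b_\sigma$. Then \eqref{eq:column} is at most $2^{j+1-a}b_\sigma=b_{\sigma j}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
\emph{Clusters.} Let $\sigma$ be open. By Claim~\ref{clm:types} and Markov's inequality,
\[\pi(T_\sigma(x))\le2^{a+1}\cdot2^{s+1}/r\le r^{-1/2}\qquad\text{and}\qquad\pi\{y:v\in T_\sigma(y)\}\le2^{a+1}b_\sigma.\]
So the sets in $\mC_0$ are clusters of depth $\lfloor\frac12\log r\rfloor$. By the Chernoff bound, w.h.p.\ each vertex is in $O(L^22^{2a})$ of them per type, and in at most $2^{3a}$ in total. Their price is $\Omega(t\log L)$, which exceeds $3a+1$. So the load is at most $1/2$.

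\emph{Eigenvalues.} Let $Q$ be the operator of a subgraph of $\omega'$. Entrywise $Q\le P_i$ for all $i$, so $Q\one_{S_\sigma(x)}\le\sum_j2^{-j}\one_{S_{\sigma j}(x)}$ for open $\sigma$. By induction, entrywise,
\[Q^s\le\sum_{\sigma\text{ flat or light}}Q^{s-|\sigma|}F_\sigma,\qquad\text{where}\quad F_\sigma f(v)=\E_{x\sim\pi}\big[h_\sigma\one_{S_\sigma(x)}(v)f(x)\big].\]
For flat $\sigma$, the kernel of $Q^{s-|\sigma|}F_\sigma$ with respect to $\pi$ is at most $r$ everywhere. For light $\sigma$, Claim~\ref{clm:types} and the Schur test give $\|F_\sigma\|\le(2^{s+1}h_\sigma b_\sigma)^{1/2}\le2^{s+1}r^{-1/2}$.

Norms of nonnegative kernels are monotone. So $Q^s$ is the sum of an operator of Hilbert--Schmidt norm $r^{1+o(1)}$ and an operator of norm $r^{-1/2+o(1)}$. Its $r^3$-th singular value is therefore at most $r^{-1/2+o(1)}\le r^{-1/3}$. Since $s\le4L/a$, we have $r^{-1/(3s)}\le2^{-\eta a/12}\le\theta$.

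\emph{States.} Draw all centers at the start. We only need to compute $S_{\sigma'}(x)$ when $x$ is a $\sigma$-center and $\sigma'$ is a prefix of $\sigma$, possibly $\sigma$ itself. Each vertex keeps a list of such sets that contain it, and an iteration takes $O(1)$ rounds. The sets $S_{\sigma'}(\cdot)$ are independent of the choice of the $\sigma$-centers, and $b_{\sigma'}\le rb_\sigma$ because $\sigma$ is not light. So by Claim~\ref{clm:types}, the lists have length $r^{1+o(1)}$ w.h.p.
\end{proof}

\subsection{Recognizing Independent Sets}\label{sec:phi}

Let $P'$ be the operator of $\omega'$. We use randomized subspace iteration \cite{HMT11}. Give each vertex a vector $\Omega(v)\in\mathbb R^{r^4}$ of independent entries $\pm w_0(v,A)^{-1/2}$, and define the features coordinatewise by
\[\Phi=(P')^{B+1}\Omega.\]
This takes $B+1$ rounds on $H_A$. The vector $D^{B+1}\Phi(v)$ has integer entries of $\poly(L)$ bits, so the computation is exact. We say that a circuit \emph{computes} the set of vertices $v$ whose feature vector it accepts.

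\begin{claim}\label{clm:span}
W.h.p., for every $f$ with $\|f\|\le1$ there is an $x\in\mathbb R^{r^4}$ with $\|P'f-x\cdot\Phi\|\le2\theta^{1/2}$.
\end{claim}
\begin{proof}
Let $\mU$ be spanned by the eigenvectors of $P'$ with $|\lambda|>\theta$, so that $\dim\mU<r^3$. In the orthonormal basis $\{\one_v/\sqrt{\pi(v)}\}$, the map $x\mapsto x\cdot\Omega$ is a multiple of a random sign matrix with at most $n$ rows and $r^4$ columns. That matrix has norm at most $\sqrt n\,r^2$. Its projection on $\mU$ has independent isotropic subgaussian columns, so w.h.p.\ all $\dim\mU$ of its singular values are at least $r^2/2$ \cite[Theorem 4.6.1]{Ver18}. Hence every $g'\in\mU$ is the projection of some $x\cdot\Omega$ with $\|x\cdot\Omega\|\le2\sqrt n\|g'\|$.

Let $g$ be the component of $f$ on the eigenvalues with $|\lambda|\ge\theta^{1/2}$. Apply the above to $g'=(P')^{-B}g$, which has norm at most $\theta^{-B/2}$. Then
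\[\|x\cdot\Phi-P'g\|\le\theta^{B+1}\cdot2\sqrt n\,\theta^{-B/2}\le\theta^{1/2},\]
since $Bt\ge L$. Also $\|P'f-P'g\|\le\theta^{1/2}$.
\end{proof}

\begin{claim}\label{clm:realizable}
There is an $r_0=r^{O(1)}$ such that the following holds w.h.p. For every independent set $I$ of $H_A$, a circuit of size $r_0$ computes a set $\widehat I$ with $\pi(I\setminus\widehat I)\le\tau^3$ and $\omega'(\widehat I\times\widehat I)\le\tau^3$.
\end{claim}
\begin{proof}
Let $\beta=(2\theta^{1/2})^{1/4}$. Take a linear function $g$ of the features with $\|g-P'\one_I\|\le\beta^4$, and let $J=\{g\le\beta^2\}$. Then
\[\beta^2\pi(I\setminus J)\le\ip{\one_{I\setminus J}}g\le\omega'(I\times I)+\beta^4=\beta^4,\qquad\omega'(J\times I)\le\ip{\one_J}g+\beta^4\le2\beta^2.\]
Next take a linear function $g'$ of the features with $\|g'-P'\one_J\|\le\beta^4$, and let $J'=\{g'\le\beta\}$. In the same way,
\[\beta\,\pi(I\setminus J')\le\omega'(I\times J)+\beta^4\le3\beta^2,\qquad\omega'(J'\times J)\le2\beta.\]
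Since $4\beta\le\tau^3$, the set $\widehat I=J\cap J'$ satisfies both bounds. It is the intersection of two linear threshold functions of the feature bits.
\end{proof}

\section{The Container Theorem}\label{sec:container}

Fix $\omega'$ and the features. The only property of $\omega'$ that we use here is the eigenvalue bound of Lemma~\ref{lem:decomp}. Let $\mI$ be the family of sets $I$ that are computed by circuits of size $r_0$ and satisfy $\omega'(I\times I)\le\tau^2$. Set
\[d_0=10\log r,\qquad\zeta=2^{-3d_0},\qquad\Lambda=2^{4B},\qquad\rho=2^{-9B}.\]

\begin{definition}[Certificates]\label{def:cert}
A \textbf{certificate} is a list of circuits that compute sets $C^0,S_1^0,S_2^0,\dots$, together with integers $d_1,d_2,\dots\in[t,3d_0]$. Its container and its clusters are
\[C=\Big\{v\in C^0:\sum_{i\ge1:\,v\in S_i^0}2^{-c(d_i)}\le\frac1{2B}\Big\},\qquad S_i=S_i^0\cap C.\]
It is \textbf{$\alpha$-valid} if $\pi(S_i)\le\alpha2^{-d_i}$ for all $i\ge1$, and the pairs of $C\times C$ inside no $S_i$ have $\omega'$-measure at most $\alpha\tau$. It \textbf{$\alpha$-contains} $I$ if $\pi(I\setminus C)\le\alpha2^{-3B}$.
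\end{definition}

\begin{theorem}\label{thm:container}
There is an $r_1=r^{O(1)}$ and a family of at most $2^{2^{12t+5}}$ certificates, each $1$-valid and of total size at most $r_1$, such that every $I\in\mI$ is $1$-contained in one of them.
\end{theorem}

\subsection{From Correlations to Certificates}

For sets $I_1,\dots,I_N\in\mI$, define
\[\bar I=\frac1N\sum_i\one_{I_i},\qquad\psi_i=\frac{\one_{I_i}-\bar I}{\sqrt N},\qquad\psi=(\psi_1,\dots,\psi_N),\qquad C^*=\{\bar I\ge2^{-4B}\}.\]
Thus $\psi(u)\cdot\psi(v)$ is the covariance of the events $u\in I_i$ and $v\in I_i$ for a random $i$, and $|\psi(v)|\le1$. We call the list \emph{decorrelated} if $N\le2^{13t}$ and $\|x\cdot\psi\|\le2^{-3t}$ for every unit vector $x\in\mathbb R^N$.

\begin{claim}\label{clm:pin}
Let $\epsilon=2^{-12t-4}$. For every nonempty $\mI'\subseteq\mI$ there is a decorrelated list such that at least a $2^{-1/\epsilon-1}$ fraction of the sets $I\in\mI'$ satisfy $\pi(I\setminus C^*)\le4\cdot2^{-4B}$.
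\end{claim}
\begin{proof}
Choose a nonempty $\mG\subseteq\mI'$ that maximizes $\|\E_{I\in\mG}\one_I\|^2+\epsilon\log|\mG|$. Comparing with $\mI'$ shows that $|\mG|\ge2^{-1/\epsilon}|\mI'|$.

Let $\|f\|=1$, and let $Y=\ip f{\one_I}\in[-1,1]$ for a random $I\in\mG$. If $Y$ is not constant, split $\mG$ according to whether $Y>\E Y$, and pick a part with probability proportional to its size. In expectation, the first term of the objective grows by at least $(\E|Y-\E Y|)^2\ge(\mathrm{Var}(Y)/2)^2$, and the second drops by at most $\epsilon$. By maximality, $\mathrm{Var}(Y)\le2\sqrt\epsilon=2^{-6t-1}$. So the covariance operator of $\one_I$ has norm at most $2^{-6t-1}$.

Now draw $N=O(2^{12t}L)$ independent sets from $\mG$ uniformly at random. By Hoeffding's inequality, with positive probability they estimate all probabilities $\Pr[v\in I]$ and $\Pr[u,v\in I]$ within $2^{-6t}/6$. Then all covariances are estimated within $2^{-6t-1}$. So the operator with kernel $\psi(u)\cdot\psi(v)$ has norm at most $2^{-6t}$, which says that the list is decorrelated.

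Finally, $\Pr[v\in I]\le2\cdot2^{-4B}$ for $v\notin C^*$. By Markov's inequality, at least half of the sets in $\mG$ have $\pi(I\setminus C^*)\le4\cdot2^{-4B}$.
\end{proof}

The next claim is the heart of the proof. Its size bound $r_2$ does not depend on $\omega''$.

\begin{claim}\label{clm:key}
There is an $r_2=r^{O(1)}$ with the following property. Fix a decorrelated list. Let $\omega''$ be a subgraph of $\omega'$ that is supported on $C^*\times C^*$ and has total measure at least $\tau$, and let $\nu$ be $\omega''$ scaled to a probability measure. Then a circuit of size $r_2$ computes a set $S$ such that either
\begin{enumerate}[label=(\alph*)]
\item $\nu(S\times V)\ge\Lambda\pi(S)+\zeta^4$, or
\item $\pi(S)\le2^{-d}$ and $\nu(S\times S)\ge2^{-(1+10\kappa)d}$ for some integer $d\in[t,3d_0]$.
\end{enumerate}
\end{claim}

We defer its proof and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:container}]
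We turn a decorrelated list into a certificate. Start with $C^0=C^*$ and no clusters. Let $\omega''$ be the restriction of $\omega'$ to the pairs of $C^0\times C^0$ that are inside no cluster. While its measure exceeds $\tau$, apply Claim~\ref{clm:key}. In case (a), delete $S$ from $C^0$. In case (b), add $S$ as a cluster of depth $d$.

Each iteration removes some fraction of the current measure. These fractions sum to at most $\ln(1/\tau)+1\le2t$. Each is at least $\zeta^4$, so there are $r^{O(1)}$ iterations. The resulting certificate has size $r^{O(1)}$ and is $1$-valid.

The fraction is at least $\Lambda\pi(S)$ in case (a), and at least $2^{-10\kappa d}\pi(S)$ in case (b). So the deleted sets have total measure at most $2t/\Lambda$, and the average load is
\[\sum_i\pi(S^0_i)2^{-c(d_i)}\le2t\cdot2^{-10\kappa t}.\]
Since $\kappa t=20B\log L$, Markov's inequality shows that $\pi(C^0\setminus C)\le2^{-4B}$. So the certificate $1$-contains every $I$ with $\pi(I\setminus C^*)\le4\cdot2^{-4B}$, because $(5+2t)2^{-4B}\le2^{-3B}$.

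Apply this repeatedly, using Claim~\ref{clm:pin} on the sets of $\mI$ that are not yet contained. Since $\log|\mI|=r^{O(1)}$, we finish after $2^{1/\epsilon+1}r^{O(1)}\le2^{2^{12t+5}}$ certificates.
\end{proof}

\subsection{Finding a Cluster with a Small Circuit}

The remainder of this section proves Claim~\ref{clm:key}. Let $P$ be the operator of $\nu$. It has norm at most $1/\tau$ on $L^1(\pi)$ and $L^2(\pi)$. By Lemma~\ref{lem:decomp}, it has fewer than $r^3$ eigenvalues of absolute value larger than $\theta/\tau$. Since $\nu(I_i\times I_i)\le\tau$ and $\nu$ is supported on $C^*\times C^*$,
\begin{equation}\label{eq:corr}
\sum_i\ip{\psi_i}{P\psi_i}=\E_{(u,v)\sim\nu}[\psi(u)\cdot\psi(v)]\le\tau-2^{-8B}\le-\rho.
\end{equation}

The eigenvectors of $P$ need not have small circuits, so we work in a subspace of functions that do. For a subspace $\mS$ with orthogonal projection $\Pi$, let $\bar P=\Pi P\Pi$. Let $\mW\subseteq\mS$ be spanned by the eigenvectors of $\bar P$ with eigenvalue at most $-\rho/2$.

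\begin{claim}\label{clm:regular}
There is a subspace $\mS$ that contains every $\psi_i$, is spanned by the indicators of $r^{O(1)}$ sets that are jointly computed by a circuit of size $r^{O(1)}$, and satisfies
\[|\ip{\one_T}{Pg-\bar Pg}|\le\zeta^2\]
for all $g\in\mW$ with $\|g\|\le1$ and all sets $T=\{f>x\}$ with $f\in\mS$ and $x\in\mathbb R$.
\end{claim}
\begin{proof}
Start with the span of $\one_{I_1},\dots,\one_{I_N}$. While some pair $(g,T)$ violates the inequality, add $\one_T$ to $\mS$. The set $T$ is a linear threshold function of the earlier generators, so it suffices to bound the number of additions.

Take as potential the sum of the squares of the $r^3$ largest singular values of $\bar P$. It is at most $r^3/\tau^2$. Let $u_1,u_2,\dots$ be orthonormal eigenvectors in $\mS$ for these singular values (a full eigenbasis if $\dim\mS<r^3$). Their span contains $\mW$, because the singular values of $\bar P$ are at most those of $P$ and $\rho/2>\theta/\tau$.

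Let $y$ be the unit vector in the direction of $\one_T-\Pi\one_T$. The violation implies $|\ip y{Pg}|>\zeta^2$. After the addition, the new operator maps $u_i$ to $\bar Pu_i+\ip y{Pu_i}y$. By Ky Fan's maximum principle, the potential grows by at least $\sum_i\ip y{Pu_i}^2>\zeta^4$. So there are at most $r^3\tau^{-2}\zeta^{-4}=r^{O(1)}$ additions.
\end{proof}

Fix this $\mS$. Choose $r_2$ so that circuits of size $r_2$ compute all linear thresholds of the generators and their pairwise products, as well as unions of two such sets. \textbf{Assume for contradiction that none of these sets satisfies (a) or (b).} We show that the functions in $\mW$ are then flat, except on a tiny set.

\begin{claim}\label{clm:flat}
Every $f\in\mW$ with $\|f\|\le1$ satisfies $\pi\{f>2^{2t}\}\le2^{-d_0}$.
\end{claim}
\begin{proof}
For an integer $d\ge1$, let $h(d)$ be the least $x\ge0$ such that $\pi\{f>x\}\le2^{-d}$ for all $f\in\mW$ with $\|f\|\le1$. Then $h$ is nondecreasing and $h(d)\le2^{d/2}$. Define
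\[\widehat h(d)=2^t\cdot d^{\,t/\log L}\cdot2^{\frac34\max\{0,\,d-d_0\}}.\]
Since $\widehat h(d_0)\le2^{2t}$, it suffices to show that $h\le\widehat h$. This holds for $d\le2t$ and for $d\ge3d_0$. Suppose that it fails, and let $d\in(2t,3d_0)$ maximize $h(d)/\widehat h(d)$. Put $d^-=\lfloor(1-\kappa)d\rfloor$. By the choice of $d$ and the form of $\widehat h$, we have $h(d)\ge1$, $h(d-1)<h(d)$, and
\begin{equation}\label{eq:growth}
h(d^-)\le(1-\kappa)^{t/\log L}h(d)\le2^{-20B}h(d),\qquad h(i)\le2^{\frac78(i-d)}h(d)\quad\text{for }i\ge d.
\end{equation}

Take any $x$ with $h(d-1)<x<h(d)$. There is an $f\in\mW$ with $\|f\|\le1$ such that $T=\{f>x\}$ has $2^{-d}<\pi(T)\le2^{1-d}$. Write $f=(2/\rho)\bar Pg$, where $g\in\mW$ and $\|g\|\le1$. By Claim~\ref{clm:regular},
\begin{equation}\label{eq:height}
x\le\frac{\ip{\one_T}f}{\pi(T)}\le\frac2\rho\cdot\frac{\ip{\one_T}{Pg}+\zeta^2}{\pi(T)}.
\end{equation}
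Let $S_i=\{g>h(i)\}$, so that $\pi(S_i)\le2^{-i}$. Pointwise,
\[g\le h(d^-)+\sum_{i=d^-}^{12d_0-1}h(i+1)\one_{S_i}+|g|\one_{S_{12d_0}}.\]
We bound the contribution of each of the three parts to the last fraction in \eqref{eq:height}.

\emph{The constant.} Since (a) fails and $\pi(T)>\zeta$, we have $\nu(T\times V)\le2\Lambda\pi(T)$. By \eqref{eq:growth}, the contribution is at most $2\Lambda2^{-20B}h(d)$.

\emph{The sum.} The set $T\cup S_i$ has measure at most $2^{-(d^--2)}$, and $d^--2\in[t,3d_0]$. Since (b) fails,
\[\nu(T\times S_i)\le2^{-(1+10\kappa)(d^--2)}\le2^{6-d-8\kappa d}.\]
Since (a) fails, also $\nu(T\times S_i)\le\Lambda2^{-i}+\zeta^4\le2\Lambda2^{-i}$. Therefore
\[\nu(T\times S_i)/\pi(T)\le\min\{2^{6-8\kappa d},\ 2\Lambda2^{d-i}\}.\]
For $i<d$, use the first bound and $h(i+1)\le h(d)$. For $i\ge d$, use the geometric mean of the two bounds with weights $\frac1{16}$ and $\frac{15}{16}$, together with \eqref{eq:growth}. In both cases, term $i$ contributes at most $64\Lambda2^{-\kappa d/2}h(d)$. There are at most $L$ terms, and $\kappa d/2\ge20B\log L$. So the sum contributes at most $\Lambda2^{-20B}h(d)$.

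\emph{The tail.} By Cauchy--Schwarz, $|g|\one_{S_{12d_0}}$ has $L^1$ norm at most $\zeta^2$. Together with the term $\zeta^2$ in \eqref{eq:height}, it contributes at most $2\zeta/\tau\le\Lambda2^{-20B}h(d)$.

Altogether, $x\le(2/\rho)\cdot4\Lambda2^{-20B}h(d)\le h(d)/2$. This is false for $x$ close to $h(d)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:key}]
Let $\varphi_i$ be the projection of $\psi_i$ on $\mW$, and let $\varphi=(\varphi_1,\dots,\varphi_N)$. We have $\E_\pi|\varphi|^2\le\sum_i\|\psi_i\|^2\le1$. The eigenvalues of $\bar P$ outside $\mW$ exceed $-\rho/2$, so \eqref{eq:corr} gives
\[\E_\nu[\varphi(u)\cdot\psi(v)]=\sum_i\ip{\varphi_i}{\bar P\varphi_i}\le-\rho/2.\]

We first truncate $\varphi$. The set $Y_x=\{|\varphi|>x\}$ is a linear threshold of pairwise products of the generators, and $\pi(Y_x)\le x^{-2}$. Since (a) fails, $\nu(Y_x\times V)\le2\Lambda x^{-2}$ for $x\le\zeta^{-2}$. For all $x$, it is at most $x^{-2}/\tau$. With $x_0=2^{14B}$, we get
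\[\E_\nu\big[|\varphi(u)|\one_{Y_{x_0}}(u)\big]=x_0\,\nu(Y_{x_0}\times V)+\int_{x_0}^\infty\nu(Y_x\times V)\,dx\le\frac{4\Lambda}{x_0}+\frac{\zeta^2}\tau\le\frac\rho4.\]
Let $\varphi'$ be $\varphi/x_0$ outside $Y_{x_0}$ and zero on it. Then $|\varphi'|\le1$ and $\E_\nu[\varphi'(u)\cdot\psi(v)]\le-2^{-24B}$.

Let $j$ be the least even integer that is at least $d_0/t$. Then $j\le10\eta B+3$, so $24Bj\le t$. By Jensen's inequality,
\begin{equation}\label{eq:lower}
\E_\nu\big[(\varphi'(u)\cdot\psi(v))^j\big]\ge2^{-24Bj}\ge2^{-t}.
\end{equation}

We now bound the same quantity from above. Let $F_\alpha$ and $G_\alpha$ be the coordinates of the tensor powers $(\varphi')^{\otimes j}$ and $\psi^{\otimes j}$. The left side of \eqref{eq:lower} is $\sum_\alpha\ip{F_\alpha}{PG_\alpha}$, and both $\sum_\alpha\|F_\alpha\|^2$ and $\sum_\alpha\|G_\alpha\|^2$ are at most $1$. Let $\Gamma$ be the operator with kernel
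\[\sum_\alpha F_\alpha(u)F_\alpha(v)=(\varphi'(u)\cdot\varphi'(v))^j.\]

For fixed $v$, the function $u\mapsto\varphi(u)\cdot\varphi'(v)$ is the projection of $\varphi'(v)\cdot\psi$ on $\mW$. Its norm is at most $2^{-3t}$, because the list is decorrelated. By Claim~\ref{clm:flat}, applied to both signs, its absolute value is at most $2^{-t}$ outside a set of measure $2\cdot2^{-d_0}$. Hence
\[\|\Gamma\|^2\le\E_{u,v\sim\pi}\big[(\varphi'(u)\cdot\varphi'(v))^{2j}\big]\le2^{-2jt}+2\cdot2^{-d_0}\le3r^{-10}.\]

Let $\Pi_0$ project on the eigenvectors of $P$ with $|\lambda|>\theta/\tau$. Its rank is less than $r^3$, so $\sum_\alpha\|\Pi_0F_\alpha\|^2=\mathrm{Tr}(\Pi_0\Gamma)\le r^3\|\Gamma\|\le2r^{-2}$. By Cauchy--Schwarz,
\[\sum_\alpha\ip{F_\alpha}{PG_\alpha}\le\frac\theta\tau+\frac1\tau\Big(\sum_\alpha\|\Pi_0F_\alpha\|^2\Big)^{1/2}\le\frac\theta\tau+\frac2{\tau r}<2^{-t}.\]
This contradicts \eqref{eq:lower}.
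\end{proof}

\section{Building the Models}\label{sec:model}

A machine does not have to follow the proof of Theorem~\ref{thm:container}. It only has to recognize valid certificates, and a random sample is enough for that.

\begin{proof}[Proof of Lemma~\ref{lem:model}]
Compute $\mC_0(A)$ by Lemma~\ref{lem:decomp}, and then the features of Section~\ref{sec:phi}. Both are $O(B)$-round algorithms on graphs of degree at most $D=2^{O(k)}$. By Claim~\ref{clm:simulate}, they take $O(\log L)$ rounds for all pieces together.

The model consists of the total measure of $\omega'$ and two samples. The first is the features of $r^{O(1)}$ independent vertices drawn from $\pi$. The second is the features of both endpoints of $r^{O(1)}$ independent pairs drawn in proportion to $\omega'$; it is empty if $\omega'=0$.

There are $2^{r^{O(1)}}$ circuits of size at most $r_0$ and certificates of size at most $r_1$. Choose the sample sizes large enough for Hoeffding's inequality and a union bound over these objects. Then w.h.p.\ the model estimates, within $\zeta\tau^3$, every quantity $\omega'(I\times I)$ and every measure that appears in Definition~\ref{def:cert}.

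The model defines a set cover instance. Its elements are the circuits of size at most $r_0$ whose set $I$ has estimated $\omega'(I\times I)\le\tau^2/2$. Its sets are the certificates of size at most $r_1$ that are $2$-valid according to the estimates. A certificate covers the elements that it $2$-contains according to the estimates. Every element computes a member of $\mI$, so Theorem~\ref{thm:container} gives a solution of size at most $2^{2^{12t+5}}$.

Let $\mN_A$ be the output, on this instance, of the deterministic NC algorithm for set cover of Berger, Rompel, and Shor \cite{BRS94}. Its approximation ratio is logarithmic in the number of elements, so $|\mN_A|\le2^{2^{13t}}$. The instance has size $2^{r^{O(1)}}$, and each of its bits can be computed from the model in space $r^{O(1)}$. Since NC is contained in polylogarithmic space, $\mN_A$ can be enumerated in space $r^{O(1)}$.

This proves (i). Every certificate in $\mN_A$ is $3$-valid, which together with Definition~\ref{def:cert} gives (ii) and (iii). For (iv), let $I$ be independent in $H_A$. The circuit for $\widehat I$ from Claim~\ref{clm:realizable} is an element of the instance, so some certificate in $\mN_A$ $3$-contains $\widehat I$. Its container satisfies $\pi(I\setminus C)\le\tau^3+3\cdot2^{-3B}\le4\cdot2^{-3B}$.
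\end{proof}

\appendix
\section{Omitted Proofs of Sections~\ref{sec:prelim} and~\ref{sec:analysis}}\label{apx}

\begin{proof}[Proof of Claim~\ref{clm:simulate}]
Choose $y=\Theta(L/k)$ so that every node reaches at most $r$ nodes within $y$ steps. Each node collects this ball in $O(\log L)$ rounds, by repeatedly looking up the balls of the nodes that it already knows. Then, in $O(1)$ rounds, it can look up the current states of all nodes in its ball and compute its own state $y$ rounds later. We repeat this $\lceil T/y\rceil$ times. Random bits are treated as part of the initial state.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:hash}]
For each power of two $N\le n$, take $J=\Theta(L)$ independent random maps from the vertices to $N$ buckets. We handle all maps in parallel. For one map, contract every bucket to a vertex. Put the buckets that contain an edge in the cover, put one edge from each of them in the matching, and apply Lemma~\ref{lem:additive} to the other buckets. This gives a cover $K$ of the contracted graph, and a matching $M$ that lifts to the original graph, with $|K|\le c_0|M|+N/L$.

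Call $N$ \emph{good} if $|K|\le N/100$ for all $J$ maps. If $N$ is not good, we have found a matching of size at least $N/(200c_0)$. If $N$ is good, let $K^*$ be the set of vertices whose bucket is in the cover for at least half of the maps. This is a vertex cover of the original graph.

We claim that $|K^*|<N$ w.h.p. Fix a set of $N$ vertices, and for each map fix a set of at most $N/100$ buckets. Consider the $JN$ pairs of a fixed vertex and a map. The probability that at least half of them land in the fixed buckets is at most $2^{JN}100^{-JN/2}=5^{-JN}$. There are at most $n^N2^{JN}$ ways to fix the sets, so a union bound proves the claim.

Output $K^*$ for the least good $N$, with the matching found for $N/2$. If $N=1$ is good, the graph has no edges. If no value is good, output all vertices, with the matching found for the largest $N$. In every case the cover is at most $400c_0$ times as large as the matching.
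\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:lowdeg}]
Let $\Delta=2^{O(k)}$ be a power of two that bounds the degrees of $U$, and start with $x_e=1/\Delta$ on all edges. In each round, freeze the vertices whose incident values sum to at least $1/2$, and double $x_e$ on the edges with no frozen endpoint. The vector $x$ remains a fractional matching. After $\log\Delta+1$ rounds the frozen vertices form a vertex cover, so $\sum_ex_e\ge\mu(U)/4$. By Claim~\ref{clm:simulate}, this takes $O(\log L+k^2/L)=O(B\log^2L)$ MPC rounds.

Now mark each edge with probability $x_e/4$, and keep the marked edges that touch no other marked edge. Each edge is kept with probability at least $x_e/8$. The resulting matching has expected size at least $\mu(U)/32$ and size at most $\mu(U)$. So it has size at least $\mu(U)/64$ with probability at least $1/64$. We output the best of $O(L)$ parallel trials.
\end{proof}

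\end{document}
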